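\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Nb}{\overline N}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}

\title[Poisson statistics for an explicit surface]{Poisson statistics for the eigenvalues of an explicit surface of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Berry--Tabor conjecture predicts that the energy levels of a typical
quantum system with integrable classical dynamics look locally like a
Poisson process. For explicitly given systems, the rigorous evidence has
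concerned the pair correlation function. In this paper we study the
desymmetrized Laplacian on an explicit real-analytic surface of
revolution of infinite area. We show that its eigenvalues have Poisson
local statistics, and in particular exponentially distributed spacings.
The result is unconditional, involves no average over parameters, and
holds along the full sequence of energies. The surface is the endpoint
of a one-parameter family. For the other members of the family we also
determine the spacing distribution, which is not Poissonian.
\end{abstract}

\maketitle

\section{Introduction}

Berry and Tabor \cite{BT} conjectured that when the classical dynamics
of a quantum system is completely integrable, its energy levels,
rescaled to have mean spacing one, are typically distributed like the
points of a Poisson process. In particular the spacings between
consecutive levels should be exponentially distributed. The prediction
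is well supported numerically, but it fails for several familiar
systems, such as the round sphere and the harmonic oscillator. It is a
long-standing problem to write down a system for which it can be proved.
In this paper we give such an example among Laplacians on surfaces.

Surfaces of revolution are integrable because angular momentum is
conserved. For $a\geq 1$ we equip the cylinder $\R\times \R/2\pi\Z$ with
the complete real-analytic metric
\begin{equation}\label{metric}
 g_a=e^{as^2+2s}\,ds^2+e^{-s^2}\,d\varphi^2 .
\end{equation}
The resulting surface has one equator and two narrowing ends, and its
area is infinite. The reflection $\varphi\mapsto-\varphi$ forces double
eigenvalues. We remove this symmetry in the usual way by considering odd
functions, that is the Dirichlet Laplacian on
\[
 \Omega=\R\times(0,\pi).
\]
Its spectrum is discrete. We list all the eigenvalues, with
multiplicity, as $\lambda_1\leq\lambda_2\leq\dots$.

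Our main result is that the Berry--Tabor prediction holds for the metric
$g_1$.

\begin{theorem}\label{thm:main}
Let $a=1$ and put $x_j=\frac14\lambda_j\exp\sqrt{\log\lambda_j}$. Then
$x_j\sim j$, and the following hold.
\begin{enumerate}
\item For disjoint bounded intervals $J_1,\dots,J_r$ and integers
$m_1,\dots,m_r\geq0$, as $X\to\infty$,
\[
 \frac1X\meas\big\{x\leq X:\ x>0,\ \#\{j:x_j\in x+J_i\}=m_i\ \text{for all }i\big\}
 \to\prod_{i=1}^r e^{-|J_i|}\frac{|J_i|^{m_i}}{m_i!}.
\]
\item For every $L>0$,
\[
 \lim_{N\to\infty}\frac1N\#\{j\leq N:\ x_{j+1}-x_j>L\}=e^{-L}.
\]
\end{enumerate}
\end{theorem}

For $a>1$ the answer is different. Set
\[
 \beta=\frac{1+a}2,\qquad B=\int_0^1y^{a/2-1}\sqrt{1-y}\,dy,\qquad
 Z(\lambda)=\begin{cases}\sqrt{\log\lambda},&a=1,\\ \zeta(a),&a>1,\end{cases}
\]
and define the mean counting function by
\begin{equation}\label{mean}
 \Nb(\lambda)=\frac{B}{2\pi}\,Z(\lambda)\,\lambda^\beta\,
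 \frac{e^{\sqrt{\log\lambda}}}{\sqrt{\log\lambda}} .
\end{equation}
For $a=1$ we have $B=\pi/2$, so that $x_j=\Nb(\lambda_j)$ in
Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:second}
Let $a>1$ and put $x_j=\Nb(\lambda_j)$. Then $x_j\sim j$, and for
$L>0$, $L\neq\zeta(a)$,
\[
 \lim_{N\to\infty}\frac1N\#\{j\leq N:\ x_{j+1}-x_j>L\}=-E_a'(L),
\]
where
\[
 E_a(L)=\prod_{n=1}^\infty\Big(1-\frac{L}{\zeta(a)n^a}\Big)_+ .
\]
\end{theorem}

For instance $E_2(L)=\sin(\sqrt{6L})/\sqrt{6L}$ for $0<L\leq\pi^2/6$,
and $E_2$ vanishes beyond that point.

\medskip
\noindent{\bf Remarks:}

Sinai \cite{Sinai} and Major \cite{Major} proved Poisson statistics for
the associated lattice point problem after averaging over random curves
of low regularity. For flat two-tori, the pair correlation was shown to
be Poissonian for almost all tori by Sarnak \cite{Sarnak}, and under
explicit Diophantine conditions by Eskin, Margulis and Mozes \cite{EMM}.
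Pair correlation results are also known for tori with a flux
\cite{Marklof}, for three-dimensional boxes \cite{KMW} and for the
three-particle Sutherland model \cite{Lutsko}. Finitely many higher
correlations have been treated for generic tori of high dimension
\cite{VanderKam}, and the triple correlation has been computed on
average over two-tori \cite{ABR}. These results on correlations do not
determine the spacing distribution. For the distinct eigenvalues of the
square torus and of related arithmetic tori, Poisson spacings were
derived from conjectures of Hardy--Littlewood type in
\cite{FKR,Heimrath}. To our knowledge, Theorem~\ref{thm:main} is the
first unconditional proof of the Poisson law for the spectrum of an
explicitly given Laplacian, counted with multiplicity.

The closest earlier work concerns sequences modulo one. Marklof and
Str\"ombergsson \cite{MS} found the gap distribution of $\log n$ modulo
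one by viewing this sequence as a superposition of arithmetic
progressions, and their answer is of the same kind as
Theorem~\ref{thm:second}. Lutsko and Technau \cite{LT} proved that
$\alpha(\log n)^A$ modulo one has Poisson statistics for $A>1$. We use
the principle behind their theorem: correlations of every order are
accessible when a sequence consists of few, very long, smooth pieces.
The use of a Vandermonde determinant to make some derivative of a phase
large also appears in \cite{TY,LT}. That a superposition of many sparse
independent spectra is Poissonian is classical, see \cite{BR}.

In our case the pieces are indexed by the angular momentum $n$. Near
energy $\lambda$, the $n$-th piece is locally an arithmetic progression,
and it carries a proportion of about
$n^{-a-1/\sqrt{\log\lambda}}/Z(\lambda)$ of the levels. For $a=1$ each
of these proportions tends to zero, and yet almost all levels have
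$n\leq\lambda^{o(1)}$. The metric \eqref{metric} was chosen to have both
properties. The main step is to show that any fixed number of these
progressions are independent, with a power saving which is uniform in
the angular momenta.

We stress that the infinite area is essential to our argument. It allows
the spectrum to be dominated by states living far out in a narrow end,
as in the examples of Simon \cite{Simon}. On a surface of revolution of
finite area, such as \eqref{metric} with $a<1$, a typical level has $n$
of order $\sqrt\lambda$. We do not settle the Berry--Tabor conjecture in
that case, nor for rectangular billiards.

\section{The surface}\label{sec:surface}

Throughout, $a\geq1$ is fixed and implied constants may depend on it.

\subsection{Separation of variables}
Put
\[
 p(s)=e^{(a+1)s^2/2+s},\qquad u=\int_0^sp(t)\,dt,\qquad \rho=e^{-s^2}.
\]
Then $u$ runs over $\R$ and $g_a=\rho\,(du^2+d\varphi^2)$. The Dirichlet
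form is therefore the Euclidean one, and by the Poincar\'e inequality in
a strip its domain is $H^1_0(\R\times(0,\pi))$. Since $\rho\to0$ at
infinity, this space embeds compactly in $L^2(\rho\,du\,d\varphi)$, and
the spectrum is discrete.

There is a basis of eigenfunctions of the form $f(u)\sin n\varphi$, with
$n\geq1$ and
\begin{equation}\label{ode}
 -\frac{d^2f}{du^2}+n^2f=\lambda\rho f,\qquad f\in H^1(\R).
\end{equation}
We call the eigenvalues of \eqref{ode} the \emph{eigenvalues of mode
$n$}, and denote by $N_n(\lambda)$ the number of them up to $\lambda$.
They are simple and exceed $n^2$. By Sturm's oscillation theorem
\cite{Weidmann}, the $j$-th eigenfunction of mode $n$ has exactly $j-1$
zeros.

For $\lambda>n^2$, the turning points of \eqref{ode} are $s=\pm\sigma$,
where
\[
 \sigma=\sigma_n(\lambda)=\sqrt{\log(\lambda/n^2)} .
\]
If $f\neq0$ is a real solution which is in $H^1$ near $+\infty$, then at
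any point with $s\geq\sigma$,
\begin{equation}\label{forbidden}
 f\,\frac{df}{du}=-\int_u^\infty
 \Big\{\Big(\frac{df}{du}\Big)^2+(n^2-\lambda\rho)f^2\Big\}\,du<0 .
\end{equation}
Thus $f$ has no zeros there and $|f|$ is decreasing. The mirror
statement holds at $-\infty$.

\subsection{The action}
Define
\begin{equation}\label{F}
 F(s)=p^2(\lambda\rho-n^2)=\lambda e^{as^2+2s}\big(1-e^{s^2-\sigma^2}\big)
\end{equation}
and
\begin{equation}\label{Phi}
 \Phi_n(\lambda)=\frac12+\frac1\pi\int_{-\sigma}^\sigma\sqrt{F(s)}\,ds .
\end{equation}
This is an increasing function of $\lambda$. Combining $s$ with $-s$ and
substituting $s^2=\sigma^2-v$, we find
\begin{equation}\label{PhiG}
 \Phi_n(\lambda)=\frac12+\frac{\lambda^\beta}{\pi n^a}\,G(\log\lambda-2\log n),
\end{equation}
where
\[
 G(z)=\int_0^z\sqrt{1-e^{-v}}\;e^{-av/2}\,\frac{\cosh\sqrt{z-v}}{\sqrt{z-v}}\,dv .
\]
Integrating along the segment from $0$ to $z$ defines $G$ as a
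holomorphic function in $\operatorname{Re}z>0$. We also put
\[
 G_1=G'+\beta G .
\]

\begin{lemma}\label{lem:G}
As $|z|\to\infty$ in the sector $|\arg z|\leq\pi/6$,
\[
 G(z)=\frac B2\,\frac{e^{\sqrt z}}{\sqrt z}\big(1+O(|z|^{-1/2})\big),\qquad
 G_1(z)=\beta G(z)\big(1+O(|z|^{-1/2})\big).
\]
\end{lemma}

\begin{proof}
We first treat $G$ in the wider sector $|\arg z|\leq\pi/4$. On the path
of integration we have $|\sqrt{1-e^{-v}}\,e^{-av/2}|\ll e^{-|v|/3}$ and
$|\cosh\sqrt{z-v}|\leq|e^{\sqrt z}|$. Hence the part $|v|>|z|^{1/4}$
contributes $O(|e^{\sqrt z}|\exp(-|z|^{1/4}/4))$. For
$|v|\leq|z|^{1/4}$,
\[
 \frac{\cosh\sqrt{z-v}}{\sqrt{z-v}}
 =\frac{e^{\sqrt z}}{2\sqrt z}\Big(1+O\Big(\frac{1+|v|}{|z|^{1/2}}\Big)\Big).
\]
By Cauchy's theorem, the integral of $\sqrt{1-e^{-v}}\,e^{-av/2}$ over
the whole ray through $z$ equals its integral over $(0,\infty)$, which
is $B$. This gives the first formula. Cauchy's estimate for
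$G(z)\sqrt z\,e^{-\sqrt z}$, on discs of radius comparable to $|z|$,
then gives $G'/G\ll|z|^{-1/2}$ in the smaller sector.
\end{proof}

\subsection{The quantization rule}
We need the Bohr--Sommerfeld rule with a power saving which is uniform
in $n$. Its proof is given in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:BS}
Let $\Lambda$ be sufficiently large, $n\leq\Lambda^{1/20}$ and
$\varepsilon=\Lambda^{-1/20}$. If $\mu\in[\Lambda/2,4\Lambda]$ is an
eigenvalue of mode $n$, then $\Phi_n(\mu)$ is within $\varepsilon$ of an
integer. Conversely, if $m\in\Z$ and
$[m-\varepsilon,m+\varepsilon]\subset\Phi_n([\Lambda/2,4\Lambda])$, then
exactly one eigenvalue $\mu$ of mode $n$ satisfies
$|\Phi_n(\mu)-m|\leq\varepsilon$.
\end{proposition}

\section{Truncation}

We next show that large angular momenta contribute few eigenvalues.

\begin{lemma}\label{lem:tail}
For large $\lambda$ and every integer $M\geq1$,
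\[
 \sum_{n>M}N_n(\lambda)\ll\sqrt\lambda\log\lambda+\Nb(\lambda)\cdot
 \begin{cases}M^{-1/\sqrt{\log\lambda}},&a=1,\\ M^{1-a},&a>1.\end{cases}
\]
\end{lemma}

\begin{proof}
Only $n<\sqrt\lambda$ contribute. Suppose $N_n(\lambda)\geq1$ and take
the eigenfunction of mode $n$ with the largest eigenvalue
$\mu\leq\lambda$. It has $N_n(\lambda)-1$ zeros. By \eqref{forbidden}
they all lie in $|s|<\sigma=\sigma_n(\lambda)$.

Cut this interval at the points where $s^2$ is an integer. On a piece
where $j\leq s^2\leq j+1$ we have
$\mu\rho-n^2\leq\lambda e^{-j}\leq e\lambda\rho$. By Sturm's comparison
theorem, consecutive zeros in the piece are at $u$-distance at least
$\pi e^{j/2}/\sqrt\lambda$. So the piece contains at most
$1+\sqrt\lambda\int\sqrt\rho\,du$ zeros, the integral being taken over
the piece. Summing, we get
\begin{equation}\label{onemode}
 N_n(\lambda)\ll\log\lambda+\sqrt\lambda\int_{-\sigma}^\sigma e^{as^2/2+s}\,ds
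 \ll\log\lambda+\frac{\lambda^\beta}{n^a}\,\frac{e^{\sigma}}{1+\sigma}.
\end{equation}

The function $e^\sigma/(1+\sigma)$ is increasing and
$\sigma\leq\sqrt{\log\lambda}$, so the case $a>1$ follows. For $a=1$ we
may assume $M<\sqrt\lambda$. We compare the sum with an integral and use
$dn/n=-\sigma\,d\sigma$:
\[
 \sum_{M<n<\sqrt\lambda}\frac{e^{\sigma_n}}{n(1+\sigma_n)}
 \leq\int_0^{\sigma_M}e^\sigma\,d\sigma
 \leq\exp\Big(\sqrt{\log\lambda}-\frac{\log M}{\sqrt{\log\lambda}}\Big).
 \qedhere
\]
\end{proof}

We now fix the notation for the next two sections. Fix $K\geq1$, let $X$
be large, and define $\Lambda$ and $M$ by
\begin{equation}\label{M}
 \Nb(\Lambda)=X,\qquad M=\big\lfloor\exp(K\sqrt{\log\Lambda})\big\rfloor .
\end{equation}
Thus $M=\Lambda^{o(1)}$. Choose $x$ uniformly at random in $[X,2X]$ and
define $\lambda$ by $\Nb(\lambda)=x$. Since
$\Nb(2\Lambda)\geq2\Nb(\Lambda)$, we have $\lambda\in[\Lambda,2\Lambda]$.
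We write $\Prob$ and $\E$ for the corresponding probability and
expectation. Until $K$ is sent to infinity, implied constants and the
rates in $o(1)$ may depend on $K$, but never on the modes $n\leq M$.

Put
\begin{equation}\label{weights}
 w_n=\frac{n^{-a-1/\sqrt{\log\Lambda}}}{Z(\Lambda)} .
\end{equation}
By \eqref{PhiG} we have
$\Phi_n'(\mu)=\pi^{-1}\mu^{\beta-1}n^{-a}G_1(\log\mu-2\log n)$, while
$\Nb'(\mu)\sim\beta\Nb(\mu)/\mu$. Lemma~\ref{lem:G} therefore gives
\begin{equation}\label{ratio}
 \frac{\Phi_n'(\mu)}{\Nb'(\mu)}=w_n\,(1+o(1))
 \qquad(n\leq M,\ \ \Lambda/2\leq\mu\leq4\Lambda).
\end{equation}
Moreover $\Lambda^{-o(1)}\leq w_n\leq1$ for $n\leq M$, and
\begin{equation}\label{sumw}
 \sum_{n\leq M}w_n\to\begin{cases}1-e^{-K},&a=1,\\ 1,&a>1.\end{cases}
\end{equation}

\section{Independence of the modes}

This section is devoted to the following estimate.

\begin{proposition}\label{prop:indep}
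Fix $k\geq1$. Uniformly for distinct $n_1,\dots,n_k\leq M$ and for arcs
$I_1,\dots,I_k\subset\R/\Z$,
\[
 \Prob\big(\Phi_{n_i}(\lambda)\bmod1\in I_i\ \text{ for all }i\big)
 =\prod_{i=1}^k|I_i|+O\big(\Lambda^{-1/(3k)}\big).
\]
\end{proposition}

Constants in this section may also depend on $k$. The difficulty is
that, by \eqref{PhiG}, the functions $\Phi_n-\frac12$ are very nearly
proportional to each other on $[\Lambda,2\Lambda]$. We separate them by
looking at $\log\lambda$ on a much longer, complex, range.

\subsection{A Wronskian}
For large $\ell$ and complex $\xi,b$ with $|\xi|<1/4$ and $|b|<K+3$,
put
\[
 \kappa_\ell(\xi,b)=\frac{G_1\big(\ell(1+\xi)-2b\sqrt\ell\big)}{G_1\big(\ell(1+\xi)\big)} .
\]
By Lemma~\ref{lem:G} this function is holomorphic, and as
$\ell\to\infty$,
\begin{equation}\label{kappa}
 \kappa_\ell(\xi,b)\to\exp\big(-b(1+\xi)^{-1/2}\big)
\end{equation}
uniformly. Define
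\[
 D_\ell(b_1,\dots,b_k)=\det\big(\partial_\xi^{\,j-1}\kappa_\ell(0,b_i)\big)_{i,j=1}^k,
 \qquad V=\prod_{i<j}(b_j-b_i).
\]

\begin{lemma}\label{lem:wronskian}
For large $\ell$ we have $|D_\ell|\gg|V|$, uniformly for
$b_1,\dots,b_k\in[0,K]$.
\end{lemma}

\begin{proof}
The function $D_\ell$ is holomorphic and antisymmetric, so $D_\ell/V$ is
holomorphic. On the torus $|b_i|=K+1+i/k$, the function $|V|$ is bounded
below. Hence, by \eqref{kappa} and Cauchy's formula for the
$\xi$-derivatives, $D_\ell/V$ converges uniformly on this torus. By the
maximum principle it converges uniformly on the polydisc inside it.

To compute the limit, put $\eta=(1+\xi)^{-1/2}$, so that $\eta=1$ and
$d\eta/d\xi=-1/2$ at $\xi=0$. The Wronskian of the functions
$e^{-b_i\eta}$ with respect to $\eta$, at $\eta=1$, is
$(-1)^{k(k-1)/2}e^{-\sum b_i}V$. Changing the variable to $\xi$
multiplies it by $(-1/2)^{k(k-1)/2}$. So $D_\ell/V$ tends to
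$2^{-k(k-1)/2}e^{-\sum b_i}$, which is bounded below on $[0,K]^k$.
\end{proof}

\subsection{Derivatives of the phase}
Let $0\neq h\in\Z^k$ and $|h|=\max|h_i|$. In the variable
$\ell=\log\lambda$, the sum $\sum h_i\Phi_{n_i}(\lambda)$ differs by a
constant from
\[
 P(\ell)=e^{\beta\ell}\sum_{i=1}^kc_i\,G(\ell-2\log n_i),\qquad
 c_i=\frac{h_i}{\pi n_i^a}.
\]

\begin{lemma}\label{lem:derivatives}
Uniformly in $h$, in distinct $n_1,\dots,n_k\leq M$ and in
$\ell\in[\log\Lambda,\log2\Lambda]$,
\[
 \max_{1\leq j\leq k}|P^{(j)}(\ell)|\geq|h|\Lambda^{\beta-o(1)},\qquad
 \max_{1\leq j\leq k+1}|P^{(j)}(\ell)|\leq|h|\Lambda^{\beta+o(1)} .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:G} and Cauchy's estimate on unit discs, for fixed $j$
and large real $y$ we have
\begin{equation}\label{cauchy}
 G^{(j)}(y)\ll e^{\sqrt y},\qquad (1/G_1)^{(j)}(y)\ll1 .
\end{equation}
The upper bound follows from the first of these estimates.

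For the lower bound put
\[
 H(z)=e^{-\beta z}P'(z)=\sum_ic_i\,G_1(z-2\log n_i),\qquad
 b_i=\frac{\log n_i}{\sqrt\ell}\in[0,K].
\]
Then
\begin{equation}\label{HG}
 \frac{H}{G_1}\big(\ell(1+\xi)\big)=\sum_ic_i\,\kappa_\ell(\xi,b_i).
\end{equation}
Since the $n_i$ are distinct, $|b_i-b_j|\geq1/(M\sqrt\ell)$ for
$i\neq j$. Lemma~\ref{lem:wronskian} gives
$|D_\ell|\geq\Lambda^{-o(1)}$. The entries of the determinant are
bounded, and $\max|c_i|\geq|h|/(\pi M^a)$. By Cramer's rule, one of the
derivatives of order $0,\dots,k-1$ of \eqref{HG} at $\xi=0$ is at least
$|h|\Lambda^{-o(1)}$ in absolute value.

On the other hand, by \eqref{cauchy} and Leibniz's rule, each of these
derivatives is
\[
 \ll\ell^{\,k}\max_{0\leq j<k}|H^{(j)}(\ell)|
 \ll\ell^{\,k}\Lambda^{-\beta}\max_{1\leq j\leq k}|P^{(j)}(\ell)| .
\]
Comparing the two estimates proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:indep}}
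By Lemma~\ref{lem:derivatives} we may cut $[\log\Lambda,\log2\Lambda]$
into $\Lambda^{o(1)}$ intervals so that on each of them a single
derivative $P^{(j)}$, with $1\leq j\leq k$, is at least
$|h|\Lambda^{\beta-o(1)}$ in absolute value throughout.

If $j\geq2$ we use van der Corput's lemma \cite[Ch.~VIII, \S1.2]{Stein}:
when $|P^{(j)}|\geq A$ on an interval, the integral of $e^{2\pi iP}$
over it is $O_j(A^{-1/j})$. If $j=1$, integration by parts bounds the
integral by a constant times
\[
 \frac1{\min|P'|}+\int\frac{|P''|}{|P'|^2}\leq\Lambda^{-\beta+o(1)} .
\]
Since $\beta\geq1$, the integral of $e^{2\pi iP}$ over any subinterval
of $[\log\Lambda,\log2\Lambda]$ is at most $\Lambda^{-1/k+o(1)}$ in
absolute value.

The random variable $\ell$ has density $e^\ell\Nb'(e^\ell)/X$ on such a
subinterval. This density and its derivative are bounded. Integrating by
parts once more, we obtain
\[
 \E\exp\Big(2\pi i\sum_{i'=1}^k h_{i'}\Phi_{n_{i'}}(\lambda)\Big)\ll\Lambda^{-1/(2k)}
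 \qquad(h\neq0).
\]
The Erd\H os--Tur\'an--Koksma inequality \cite[Theorem~1.21]{DT} states
that a probability measure $\nu$ on $\R^k/\Z^k$ differs from Lebesgue
measure on any box by
\[
 \ll_k\frac1Q+\sum_{0<|h|\leq Q}\frac{|\widehat\nu(h)|}{\prod_i\max(1,|h_i|)},
\]
for every integer $Q\geq1$. Taking $Q=\lfloor\Lambda\rfloor$ completes
the proof. \qed

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:second}}

\subsection{The mean density}
By Proposition~\ref{prop:BS} and \eqref{ratio}, a mode $n\leq M$ has
$w_nX(1+o(1))+O(1)$ eigenvalues $\mu$ with $\Nb(\mu)\in[X,2X]$. By
Lemma~\ref{lem:tail},
\begin{equation}\label{tailX}
 \limsup_{X\to\infty}\frac1X\sum_{n>M}N_n(4\Lambda)\leq Ce^{-K},
\end{equation}
with $C$ independent of $K$. We sum over $n$, use \eqref{sumw} and
$M=o(X)$, and let $K\to\infty$. This gives
$\#\{j:x_j\in[X,2X]\}\sim X$. Summing over dyadic intervals, we conclude
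that $x_j\sim j$.

\subsection{Reduction to arithmetic progressions}
For a bounded interval $J$, let $S_n(J)$ be the number of eigenvalues
$\mu$ of mode $n$ with $\Nb(\mu)\in x+J$. For $n\leq M$, let $Y_n(J)$ be
the number of points in $J$ of the progression
\[
 \mathcal L_n=\Big\{\frac{m-\Phi_n(\lambda)}{w_n}:\ m\in\Z\Big\}.
\]

\begin{lemma}\label{lem:model}
For fixed $J$, with probability $1-o(1)$ we have $S_n(J)=Y_n(J)$ for all
$n\leq M$.
\end{lemma}

\begin{proof}
By \eqref{ratio} and the mean value theorem, for
$\mu\in[\Lambda/2,4\Lambda]$,
\[
 \frac{\Phi_n(\mu)-\Phi_n(\lambda)}{w_n}=\big(\Nb(\mu)-x\big)(1+o(1)).
\]
Also $\varepsilon/w_n=o(1)$, where $\varepsilon$ is as in
Proposition~\ref{prop:BS}. That proposition therefore matches the points
$\Nb(\mu)-x$ of mode $n$ with the points of $\mathcal L_n$, moving those
in any fixed bounded set by $o(1)$, uniformly in $x$ and $n\leq M$.

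Fix $\delta>0$, and let $J^+$ and $J^-$ be obtained by lengthening and
shortening $J$ by $\delta$ at both ends. For large $X$, both $S_n(J)$
and $Y_n(J)$ lie between $Y_n(J^-)$ and $Y_n(J^+)$. By
Proposition~\ref{prop:indep} with $k=1$, the probability that they
differ for some $n\leq M$ is at most
\[
 \sum_{n\leq M}\E\big(Y_n(J^+)-Y_n(J^-)\big)
 \leq4\delta\sum_{n\leq M}w_n+O(M\Lambda^{-1/3})\leq4\delta+o(1).
\]
Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

A given eigenvalue $\mu$ satisfies $\Nb(\mu)\in x+J$ with probability at
most $|J|/X$. Hence for any integer $M_0\geq1$ and large $X$,
\begin{equation}\label{discard}
 \Prob\big(S_n(J)\neq0\text{ for some }n>M_0\big)
 \leq\frac{|J|}X\sum_{n>M_0}N_n(4\Lambda).
\end{equation}

\subsection{The counting statistics}
Suppose first that $a=1$. Let $J_1,\dots,J_r$ be disjoint bounded
intervals and put $Y(J_i)=\sum_{n\leq M}Y_n(J_i)$. We have
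$\max_n w_n=(\log\Lambda)^{-1/2}\to0$. So for large $X$ each progression
$\mathcal L_n$ has at most one point in $\bigcup J_i$, and it has a
point in $J_i$ exactly when $\Phi_n(\lambda)$ modulo one lies in a
certain arc of length $w_n|J_i|$.

Write $(y)_m=y(y-1)\cdots(y-m+1)$. Let $m_1,\dots,m_r\geq0$ and
$k=\sum m_i\geq1$. The product $\prod_i(Y(J_i))_{m_i}$ counts the
ordered $k$-tuples of distinct modes whose first $m_1$ progressions meet
$J_1$, whose next $m_2$ progressions meet $J_2$, and so on. By
Proposition~\ref{prop:indep},
\[
 \E\prod_{i=1}^r\big(Y(J_i)\big)_{m_i}
 =\prod_{i=1}^r|J_i|^{m_i}
 \sum_{\substack{n_1,\dots,n_k\leq M\\ \text{distinct}}}w_{n_1}\cdots w_{n_k}
 +O\big(M^k\Lambda^{-1/(3k)}\big).
\]
The remainder tends to zero because $M=\Lambda^{o(1)}$. Since
$\max w_n\to0$, the sum tends to $(1-e^{-K})^k$ by \eqref{sumw}.

These are the mixed factorial moments of independent Poisson variables
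with means $(1-e^{-K})|J_i|$. By the method of moments, the vector
$(Y(J_i))_i$ converges to them in distribution. By
Lemma~\ref{lem:model}, \eqref{discard} and \eqref{tailX}, this vector
agrees with the vector of counts $\#\{j:x_j\in x+J_i\}$ outside an event
of probability at most $Ce^{-K}\sum|J_i|+o(1)$. Letting $X\to\infty$ and
then $K\to\infty$, we obtain Theorem~\ref{thm:main}(i) with $[X,2X]$ in
place of $[0,X]$. Summation over dyadic intervals gives the statement
itself.

Now suppose that $a>1$, and fix $M_0$. By Proposition~\ref{prop:indep},
the numbers $\Phi_1(\lambda),\dots,\Phi_{M_0}(\lambda)$ become
independent and uniform modulo one. Also $w_n\to n^{-a}/\zeta(a)$ for
fixed $n$. Hence
\[
 \Prob\big(Y_n((0,L])=0\text{ for all }n\leq M_0\big)\to
 \prod_{n\leq M_0}\Big(1-\frac L{\zeta(a)n^a}\Big)_+ .
\]
By Lemma~\ref{lem:tail}, the right side of \eqref{discard} is
$O(LM_0^{1-a})+o(1)$. We apply Lemma~\ref{lem:model}, let
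$M_0\to\infty$ and sum over dyadic intervals.

Setting $E_1(L)=e^{-L}$, we have now shown for every $a\geq1$ and $L>0$
that
\begin{equation}\label{void}
 \frac1X\meas\big\{x\in[0,X]:\ (x,x+L]\text{ contains no }x_j\big\}\to E_a(L).
\end{equation}

\subsection{The spacings}
We pass from \eqref{void} to spacings by a standard convexity argument.
Put
\[
 T_N(L)=\frac1{x_N}\sum_{j<N}(x_{j+1}-x_j-L)_+ .
\]
For large $N$ this is, up to $O(1/x_N)$, the left side of \eqref{void}
with $X=x_N$. So $T_N(L)\to E_a(L)$ for all $L>0$. The functions $T_N$
are convex. Therefore their right derivatives converge to $E_a'(L)$ at
every $L>0$ where $E_a$ is differentiable, which excludes only
$L=\zeta(a)$ when $a>1$. The right derivative of $T_N$ is
\[
 -\frac1{x_N}\#\{j<N:\ x_{j+1}-x_j>L\},
\]
and $x_N\sim N$. This proves Theorem~\ref{thm:main}(ii) and
Theorem~\ref{thm:second}. \qed

\appendix

\section{Proof of the quantization rule}\label{sec:appendix}

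We prove Proposition~\ref{prop:BS} by the classical method of matching
Airy and Liouville--Green approximations \cite{Olver}, keeping track of
the dependence on $n$. Let $\lambda\in[\Lambda/2,4\Lambda]$. For large
$\Lambda$ we have $n\leq\lambda^{1/10}$, so that
$\frac45\log\lambda\leq\sigma^2\leq\log\lambda$.

Choose $u_0$ so large that $4\Lambda\rho\leq n^2/2$ for $|u|\geq u_0$.
By the Lax--Milgram lemma, the differential equation in \eqref{ode} has
unique solutions $f_\pm$ which are in $H^1$ near $\pm\infty$ and satisfy
$f_\pm(\pm u_0)=1$, and they depend continuously on $\lambda$. Then
$\lambda$ is an eigenvalue exactly when their Wronskian vanishes.

The substitution $f=p^{1/2}y$ turns \eqref{ode} into
\begin{equation}\label{normal}
 \frac{d^2y}{ds^2}+(F+q)y=0,\qquad
 q=\frac{p''}{2p}-\frac{3p'^2}{4p^2}\ll1+s^2,
\end{equation}
with $F$ as in \eqref{F}. Let $y_\pm$ correspond to $f_\pm$. Put
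\[
 z_\pm=F^{1/4}y_\pm\quad(|s|<\sigma),\qquad
 \tau_+=\int_0^\sigma\sqrt F\,ds,\qquad \tau_-=\int_{-\sigma}^0\sqrt F\,ds .
\]

\begin{lemma}\label{lem:angle}
There are $R_\pm>0$ and $\theta_\pm=\tau_\pm+\pi/4+O(\lambda^{-3/40})$
such that at $s=0$,
\[
 \Big(z_\pm,\ F^{-1/2}\frac{dz_\pm}{ds}\Big)=R_\pm(\sin\theta_\pm,\ \mp\cos\theta_\pm).
\]
\end{lemma}

\begin{proof}
We treat $y=y_+$. The proof for $y_-$ is the same after replacing $s$ by
$-s$, which only changes the sign of the linear terms in the exponents
of $F$ and $p$.

\emph{Near the turning point.} For $|s-\sigma|\leq1/\sigma$ we have
\begin{equation}\label{linear}
 F(s)=A(\sigma-s)\big(1+O(\sigma|s-\sigma|)\big),\qquad |F(s)|\asymp A|s-\sigma|,
\end{equation}
where $A=2\sigma\lambda e^{a\sigma^2+2\sigma}\geq\lambda^{17/10}$. Put
\[
 t=A^{1/3}(s-\sigma),\qquad T=\lambda^{1/20},\qquad \delta=\lambda^{-2/5}.
\]
For $|t|\leq T$, equation \eqref{normal} becomes
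\[
 y_{tt}=(t+e(t))\,y,\qquad e(t)\ll\sigma A^{-1/3}T^2+\sigma^2A^{-2/3}\ll\delta .
\]
By \eqref{forbidden}, and because $p$ is increasing for $s\geq\sigma$,
we have $y>0$ and $y_t<0$ for $t\geq0$. Multiply $y$ by a positive
constant so that $y^2+y_t^2=1$ at $t=1$. On $[1,T]$ the function $y$ is
convex and decreasing, so $y$ and $|y_t|$ are at most $1$ there.

The function $W=\Ai\cdot y_t-\Ai'\cdot y$ satisfies $W_t=e\,\Ai\cdot y$
and $W(T)\ll e^{-T}$. Hence $W(1)\ll\delta$. The vectors $(y,y_t)$ and
$(\Ai,\Ai')$ at $t=1$ lie in the same quadrant. It follows that
$(y,y_t)=c\,(\Ai,\Ai')+O(\delta)$ at $t=1$, with $c>0$ and $c\asymp1$.

On $[-T,1]$ the Airy functions $\Ai$ and $\Bi$ are bounded, and their
derivatives are $O(T^{1/4})$. Since $\delta T\to0$, variation of
constants and Gronwall's inequality give
\[
 y=c\Ai+O(\delta T),\qquad y_t=c\Ai'+O(\delta T^{5/4})
\]
on this interval. With $\omega=\frac23T^{3/2}+\frac\pi4$, the standard
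asymptotics \cite[Ch.~11]{Olver} read
\begin{align*}
 \Ai(-T)&=\pi^{-1/2}T^{-1/4}\big(\sin\omega+O(T^{-3/2})\big),\\
 \Ai'(-T)&=-\pi^{-1/2}T^{1/4}\big(\cos\omega+O(T^{-3/2})\big).
\end{align*}

Now use $\tau=\int_s^\sigma\sqrt F$ as the variable and put
$z=F^{1/4}y$, so that
\[
 z_\tau=-F^{-1/4}y_s-\tfrac14F'F^{-3/2}z .
\]
Let $s_1=\sigma-TA^{-1/3}$ be the point where $t=-T$. At $s_1$, formulas
\eqref{F} and \eqref{linear} give $F=A^{2/3}T(1+O(\delta))$,
$\tau=\frac23T^{3/2}+O(\delta)$ and $F'F^{-3/2}\ll T^{-3/2}$. Since
$\delta T^{5/4}\ll T^{-3/2}$, we conclude that
\begin{equation}\label{match}
 (z,z_\tau)=R(\sin\theta,\cos\theta),\qquad R>0,\qquad
 \theta=\tau+\frac\pi4+O(T^{-3/2})
\end{equation}
at $s=s_1$.

\emph{Away from the turning point.} On $[0,s_1]$ the function $z$
satisfies
\[
 z_{\tau\tau}+(1+\psi)z=0,\qquad \psi=\frac qF+F^{-3/4}(F^{-1/4})'' .
\]
So the angle $\theta$ of $(z,z_\tau)$ satisfies
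$\theta_\tau=1+\psi\sin^2\theta$. From \eqref{F},
\[
 |q|+\Big|\frac{F'}F\Big|^2+\Big|\frac{F''}F\Big|\ll\Big(\sigma+\frac1{\sigma-s}\Big)^2
 \qquad(0\leq s<\sigma).
\]
We have $F\gg\lambda$ for $0\leq s\leq\sigma-1/\sigma$, and
\eqref{linear} applies on the rest of the interval. Therefore
\[
 \int|\psi|\,d\tau\ll\sigma^3\lambda^{-1/2}
 +A^{-1/2}\int_{TA^{-1/3}}^\infty v^{-5/2}\,dv\ll T^{-3/2}.
\]
Thus \eqref{match} remains valid at $s=0$. Since
$T^{-3/2}=\lambda^{-3/40}$, this proves the lemma.
\end{proof}

By Lemma~\ref{lem:angle}, the Wronskian
$f_-\,df_+/du-f_+\,df_-/du$ is a positive multiple of
$-\sin(\theta_++\theta_-)$. By \eqref{Phi},
\[
 \theta_++\theta_-=\pi\Phi_n(\lambda)+O(\lambda^{-3/40}),
\]
and the remainder is $o(\varepsilon)$. Hence at an eigenvalue,
$\Phi_n(\lambda)$ is within $\varepsilon$ of an integer. The Wronskian
has opposite signs at the two points where $\Phi_n=m\pm\varepsilon$, so
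there is an eigenvalue between them.

It remains to see that there is only one. At such an eigenvalue
$\theta_++\theta_-=\pi m$. By Lemma~\ref{lem:angle}, $f_+$ is then a
positive multiple of $(-1)^{m+1}f_-$. Since $f_\pm$ is positive near
$\pm\infty$, the number of zeros of the eigenfunction is congruent to
$m+1$ modulo $2$. Consecutive eigenfunctions of mode $n$ have numbers of
zeros of opposite parity, so they cannot correspond to the same $m$.
This completes the proof of Proposition~\ref{prop:BS}. \qed

\end{document}
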